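# The Codimension of a Discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\colon X\to Y$ be a proper flat map of relative dimension $r\ge1$ between complex manifolds, or a generically smooth one between regular schemes. Let $\Delta\subset Y$ be the set of points whose fibre is not smooth. For $r=1$, a theorem of Dolgachev, Ramanujam and Simha says that $\Delta$ is a divisor when $X$ and $Y$ are smooth complex varieties. For general $r$, the height inequality for maximal minors bounds the codimension of each component of $\Delta$ by $r+1$. We find the best bound in characteristic zero: *every component of $\Delta$ has codimension at most $r$, and every value from $1$ to $r$ occurs.* In residue characteristic $p$, we prove the same bound unless the fibre has an irreducible connected component whose multiplicity is a positive power of $p$.

## 1. The Bound and Its Consequences

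**(1.1)** *Introduction.* We work in two settings.

- In the *analytic case*, $f\colon X\to Y$ is a proper holomorphic map of complex manifolds.
- In the *algebraic case*, $f\colon X\to Y$ is a proper morphism of regular Noetherian schemes, with smooth generic fibre.

In both cases $Y$ is connected, $f$ is flat, and the fibres have pure dimension $r\ge1$.

Let $\Sigma\subset X$ be the closed set where $f$ is not smooth, and let $\Delta:=f(\Sigma)$ be the *discriminant*. Fix an irreducible component of $\Delta$, and denote its codimension in $Y$ by $c$. In the algebraic case, let $y$ be its generic point and $p$ the characteristic of $k(y)$. The *multiplicity* of a component of a geometric fibre is the length of the local ring of that fibre at the generic point of the component.

**Theorem.** (1) *We have*
$$c\le r$$
*in each of the following situations:*

- (a) *the analytic case;*
- (b) *the algebraic case with $p=0$;*
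- (c) *the algebraic case, when $f$ is projective, the generic fibre is geometrically connected, and its degree or one of its Chern numbers is prime to $p$.*

(2) *In the algebraic case, $c\le r+1$ always. If $c=r+1$, then $p>0$, and every singular connected component of the geometric fibre over $y$ is irreducible, of multiplicity $p^a$ for some $a\ge1$.*

(3) *Let $V$ be a smooth projective variety of dimension $r$ over an algebraically closed field, and let $1\le c\le r$. Then there is a flat projective morphism from a smooth variety to $\mathbf A^c$ whose discriminant is the origin and whose other closed fibres are birational to $V$.*

The proof is given in Section 2. Parts (1) and (3) determine all possible codimensions of discriminants in characteristic zero. No Kähler or projectivity hypothesis is needed in (a) or (b).

In positive residue characteristic the result is incomplete. I do not know whether the exception allowed by (2) occurs for some $r\ge2$.

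**(1.2)** *Earlier work.* In relative dimension $0$, the discriminant is a divisor by the Zariski–Nagata theorem. Mumford asked whether the same is true for families of curves with smooth total space and base. This was proved by Dolgachev [D] and Ramanujam [Ra], and for complex manifolds by Simha [S]. For $r=1$, Part (1) recovers their theorem in characteristic zero.

Purity fails in higher relative dimension. As I recall, the first example is due to Mumford and appears in [Ra]. So the question becomes how large the codimension can be.

The best general bound that I know in the literature is $c\le r+1$. It follows from the bound $r+1$ on the codimension of $\Sigma$ in $X$; see Dolgachev [D] and, for a much wider class of morphisms, Källström [K]. That bound is an instance of the Eagon–Northcott height inequality [EN], and we recall its proof in (2.2). Thus the new point in (1) is the exclusion of the value $r+1$. For $r=1$, this exclusion is the whole content of the purity theorem for curves.

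A second relative of (1) is the inequality of Goresky and MacPherson; see [N, §7.3]. It says that the supports in the decomposition theorem for $f$ have codimension at most $r$. It concerns rational cohomology, and so does not bound $\Delta$. For instance, a multiple fibre of an elliptic surface can have the rational cohomology of a smooth fibre.

Multiple fibres are exactly what must be excluded when $c=r+1$. Like Goresky and MacPherson, we play Poincaré duality against the dimension of the fibres. We do so with integral or finite coefficients, and use the cohomology of the punctured base in place of the decomposition theorem.

**(1.3)** *Tests for smoothness.* In characteristic zero, (1) can be restated as follows: *if $f$ is smooth over the complement of a closed subset of codimension at least $r+1$, then $f$ is smooth.*

In particular, take $Y=\mathbf P^N$. *If $f$ is smooth over the points of a single closed subvariety of dimension $r$, then $f$ is smooth.* Indeed, a nonempty discriminant has dimension at least $N-r$, so it meets every such subvariety.

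**(1.4)** *The hypotheses.* Properness is essential. Consider the map
$$\mathbf C^{2r+1}\to\mathbf C^{r+1},\qquad (x,u,z)\mapsto\Big(x^2+\sum_{i=1}^r u_iz_i,\ u_1,\dots,u_r\Big).$$
All its fibres have dimension $r$, so it is flat. Its critical set is $\{x=0,\ u=0\}$, which maps to the origin. So the bound $r+1$ is attained, and no argument local on $X$ can improve it.

Flatness is essential too. The map $\mathrm{Bl}_0(\mathbf A^c)\times\mathbf P^r\to\mathbf A^c$ fails to be smooth exactly over the origin, for every $c\ge2$.

**(1.5)** *The extreme case.* The method also restricts the fibres that occur when $c=r$. In the analytic case, cut $Y$ by a general $c$-dimensional ball transverse to the given component of $\Delta$, as in (2.1). Assume that the nearby fibre $F$ is connected. Write the cycle of the singular fibre as $m_1C_1+\dots+m_kC_k$.

If $c=r$, then the $C_i$ are compact cycles of middle dimension in the preimage of the ball, so they have intersection numbers.

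**Proposition.** *Suppose $c=r\ge2$ and $H_1(F,\mathbf Z)=0$. Then $\gcd(m_1,\dots,m_k)=1$, and the numbers $C_i\cdot C_j$ define a unimodular form on $\mathbf Z^k/\mathbf Z(m_1,\dots,m_k)$.*

The proof is given in (2.7).

## 2. Proof of the theorem and proposition

**(2.1)** *Reduction to an isolated singular fibre.* In the algebraic case, replace $Y$ by the spectrum of the strict henselization of $\mathcal O_{Y,y}$. This base change is a limit of étale maps, so $X$ and $Y$ remain regular. Now $\dim Y=c$, and $f$ is smooth away from the closed fibre.

Since $Y$ is henselian and $f$ is proper, the connected components of $X$ correspond bijectively to those of the closed fibre. That fibre is homeomorphic to the geometric fibre, because the residue field is separably closed. We treat the components one at a time, discarding those that are smooth over $Y$.

In the analytic case, choose a smooth point of $\Delta$ lying on the given component. Choose coordinates $(t,s)$ near it in which $\Delta=\{t=0\}$, where $t=(t_1,\dots,t_c)$. By Sard's theorem, $s\circ f$ has regular values $s_0$ arbitrarily near $0$. Replace $Y$ by a small ball about $y:=(0,s_0)$ in $\{s=s_0\}$. Its preimage is a manifold, and the fibres are unchanged. Replace $X$ by a connected component of this preimage on which $f$ is not a submersion.

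In both cases, $X$ is now connected, $f$ is surjective, and $\Delta=\{y\}$. Set
$$X_0:=f^{-1}(y),\qquad U:=Y-\{y\},\qquad X^*:=X-X_0 .$$
Then $X^*$ is connected. Let $F$ be a geometric fibre over a point of $U$. Let $C_1,\dots,C_k$ be the components of the geometric fibre over $y$, and $m_1,\dots,m_k$ their multiplicities.

We fix the coefficients $\Lambda$ of cohomology as follows.

- In the algebraic case, use étale cohomology with $\Lambda=\mathbf Z/\ell$, where $\ell\ne p$ is a prime. Trivialize Tate twists by choosing a root of unity.
- In the analytic case, use $\Lambda=\mathbf Z$, and pass to the direct limit over shrinking balls $Y$.

By proper base change,
$$H^q(X)=H^q(X_0),\quad\text{and this group vanishes for }q>2r.\tag{2.1.1}$$

**(2.2)** **Lemma.** *We have $c\le r+1$. If $c=r+1$, then $m_i>1$ for some $i$.*

*Proof.* Locally, $X$ is a closed subspace of a space smooth over $Y$, of relative dimension $N$ say. Both spaces are regular, so $X$ is cut out by a regular sequence, whose length is $N-r$. Hence $\Sigma$ is defined by the maximal minors of an $(N-r)\times N$ Jacobian matrix.

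The height inequality says that, in a Noetherian ring, a minimal prime of the ideal of maximal minors of an $n\times m$ matrix, with $n\le m$, has height at most $m-n+1$; see [EN] or [KT, (1.3)]. So every component of $\Sigma$ has codimension at most $r+1$ in $X$.

On the other hand, $\Sigma$ is a nonempty subset of $X_0$, and $X_0$ has pure codimension $c$ by flatness. Therefore $c\le r+1$. If equality holds, then $\Sigma$ contains a component of $X_0$. The geometric fibre is then nonreduced along the corresponding $C_i$. ∎

**(2.3)** **Lemma.** *Suppose $c\ge2$ and $H^{2c-1}(F)=0$. Then the following sequence is exact:*
$$H^{2c}_y(Y)\xrightarrow{\ f^*\ }H^{2c}_{X_0}(X)\longrightarrow H^{2c}(X).$$

*Proof.* The group $H^q_y(Y)$ is $\Lambda$ for $q=2c$, and is $0$ otherwise. In the algebraic case, this is Gabber's absolute purity theorem [Ri, 3.1.1]. Hence $H^a(U)$ is $\Lambda$ for $a=0$ and $a=2c-1$, and is $0$ otherwise.

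Moreover, $U$ is simply connected, since $c\ge2$. In the algebraic case, this is the Zariski–Nagata theorem.

Over $U$, the map $f$ is smooth and proper. So the sheaves $R^bf_*\Lambda$ are locally constant there, and hence constant. As $X^*$ is connected, so is $F$. Thus the Leray spectral sequence of $X^*\to U$ has just two nonzero columns:
$$E_2^{0,b}=H^b(F),\qquad E_2^{2c-1,b}=H^b(F).\tag{2.3.1}$$

In total degree $2c-1$, the term $E_2^{0,2c-1}$ vanishes by hypothesis. Hence the edge map
$$f^*\colon H^{2c-1}(U)\to H^{2c-1}(X^*)$$
is surjective.

Now consider the commutative diagram
$$\begin{array}{ccccc}
H^{2c-1}(U)&\xrightarrow{\ \sim\ }&H^{2c}_y(Y)\\
\downarrow&&\downarrow\\
H^{2c-1}(X^*)&\longrightarrow&H^{2c}_{X_0}(X)&\longrightarrow&H^{2c}(X).
\end{array}$$
Its lower row is exact and its left vertical map is surjective. The assertion follows. ∎

**(2.4)** **Lemma.** *There is an isomorphism $H^{2c}_{X_0}(X)\cong\Lambda^k$ under which $f^*$ carries a generator of $H^{2c}_y(Y)$ to $(m_1,\dots,m_k)$.*

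*Proof.* In the analytic case, $X$ is an oriented manifold of real dimension $2c+2r$. So duality gives
$$H^{2c}_{X_0}(X)=H_{2r}(X_0)=\bigoplus\mathbf Z[C_i].$$
The coefficient of $[C_i]$ in a class is found by restricting the class to a small $c$-dimensional ball $S$ transverse to $C_i$ at a general point $x$. For the pullback of the orientation class of $(Y,y)$, this coefficient is the local degree of the finite map $S\to Y$ at $x$. That degree is the length of $\mathcal O_{S,x}/(t_1,\dots,t_c)$, which is $m_i$.

In the algebraic case, set $K:=Rf_*\Lambda$. Since $f$ is flat of relative dimension $r$, it has a trace map
$$\mathrm{Tr}\colon K[2r]\to\Lambda,$$
which commutes with base change [SGA4, XVIII, 2.9]. On the stalks at $y$, it induces the map
$$H^{2r}(X_0)=\Lambda^k\to\Lambda,\qquad (a_i)\mapsto\sum m_ia_i.\tag{2.4.1}$$

The adjoint map $\Lambda[2r]\to f^!\Lambda$ is an isomorphism. Indeed, the question is local on $X$. So we may factor $f$ as a closed embedding of regular schemes followed by a smooth map. The Gysin map of each factor is an isomorphism, by absolute purity for the first and by Poincaré duality for the second. Their composite is the Gysin map of $f$. Since $f$ is flat, the latter is adjoint to the trace; see [Ri, §2.5].

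Applying $Rf_*$, we obtain an isomorphism
$$K[2r]\xrightarrow{\ \sim\ }R\mathcal Hom(K,\Lambda).$$
By construction, it identifies the unit $\Lambda\to K$ with the dual of $\mathrm{Tr}$.

Let $i$ denote the inclusion of $y$. Then
$$i^!R\mathcal Hom(K,\Lambda)=R\mathrm{Hom}(i^*K,\,i^!\Lambda)$$
naturally in $K$, and $i^!\Lambda=\Lambda[-2c]$. Therefore $H^{2c}_{X_0}(X)$ is the dual of $H^{2r}(X_0)$, and $f^*$ is the transpose of (2.4.1). ∎

**(2.5)** *Proof of (1) and (2).* By (2.2), we have $c\le r+1$. Suppose $c=r+1$. Then $c\ge2$ and $2c-1>2r$. Hence $H^{2c-1}(F)=0$, and $H^{2c}(X)=0$ by (2.1.1). So (2.3) and (2.4) show that the map
$$\Lambda\to\Lambda^k,\qquad 1\mapsto(m_1,\dots,m_k),$$
is surjective. Thus $k=1$, and $m_1$ is a unit in $\Lambda$. However, $m_1>1$ by (2.2).

In the analytic case $\Lambda=\mathbf Z$, and we have a contradiction. In the algebraic case, we may take for $\ell$ any prime other than $p$. So $p>0$, and $m_1$ is a positive power of $p$. This proves (2), and it proves (1) under (a) or (b).

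Assume (c), and suppose still that $c=r+1$. By Zariski's connectedness theorem, the whole geometric fibre over $y$ is connected. So its cycle is $m_1C_1$, and $p$ divides $m_1$.

Embed $X$ in $P:=\mathbf P^N_Y$ by the embedding that defines the degree. This embedding is regular; let $\mathcal N$ be its normal bundle. Form the virtual bundle
$$T:=T_{P/Y}|X-\mathcal N .$$
It restricts to the class of the tangent bundle on the generic fibre.

Let $\gamma$ be any monomial of weight $r$ in $c_1(\mathcal O(1))$ and the Chern classes of $T$. The degree of $\gamma$ on the fibres of a flat proper family is constant [F, 20.3]. Hence
$$\int_F\gamma=m_1\int_{C_1}\gamma\equiv0\pmod p .$$
So $p$ divides the degree and all the Chern numbers of $F$, contrary to (c). ∎

**(2.6)** *Proof of (3).* Let $W$ be the blowup of $V$ at a point. Its exceptional divisor is $\mathbf P^{r-1}$, which contains a linear subspace $L\cong\mathbf P^{c-1}$. Set
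$$Z:=\{(x,t)\in L\times\mathbf A^c : x_1t_1+\dots+x_ct_c=0\}.$$
Then $Z$ is a vector bundle of rank $c-1$ over $L$. So $Z$ is smooth, and its codimension in $W\times\mathbf A^c$ is $r-c+2$.

Let $X$ be the blowup of $W\times\mathbf A^c$ along $Z$, and let $f\colon X\to\mathbf A^c$ be the induced map. Then $X$ is smooth and $f$ is projective.

Away from the origin, $Z$ is smooth over $\mathbf A^c$, because its fibres are hyperplanes in $L$ (empty if $c=1$). So $f$ is smooth there, and its closed fibres are blowups of $W$.

Over the origin, the fibre of $Z$ is all of $L$. So $f^{-1}(0)$ has two components. One is birational to $W$, and the other is a $\mathbf P^{r-c+1}$-bundle over $L$. Both have dimension $r$. Thus $f$ is an equidimensional map of smooth varieties, and so is flat.

Finally, $f^{-1}(0)$ is connected, since it maps properly onto $W$ with connected fibres. Being reducible, it is singular. ∎

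**(2.7)** *Proof of the proposition.* Here $c=r$. Use (2.4) and (2.1.1) to identify $H^{2r}_{X_0}(X)$ with $\mathbf Z^k$, and $H^{2r}(X)$ with its dual. The natural map between these groups is then the intersection matrix $Q:=(C_i\cdot C_j)$. Set $m:=(m_1,\dots,m_k)$.

By Poincaré duality, $H^{2r-1}(F)=H_1(F)=0$. So (2.3) and (2.4) give
$$\ker Q=\mathbf Zm .$$
The kernel of a map of free abelian groups is saturated. Hence $\gcd(m_i)=1$.

Also $H^1(F)=0$. So, by (2.3.1), the group $H^{2r}(X^*)$ embeds in $H^{2r}(F)=\mathbf Z$. The cokernel of $Q$ embeds in $H^{2r}(X^*)$, so it is torsion-free.

Thus the image of $Q$ is a saturated subgroup of rank $k-1$. Since $Q$ is symmetric, this image lies in the annihilator of $m$, and hence is equal to it. In other words, $Q$ maps $\mathbf Z^k/\mathbf Zm$ isomorphically onto its dual. ∎

## References

[D] I. Dolgachev, *On the purity of the degeneration loci of families of curves*, Invent. Math. **8** (1969), 34–54.

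[EN] J. A. Eagon and D. G. Northcott, *Ideals defined by matrices and a certain complex associated with them*, Proc. Roy. Soc. London Ser. A **269** (1962), 188–204.

[F] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[K] R. Källström, *Purity of branch and critical locus*, J. Algebra **379** (2013), 156–178.

[KT] S. Kleiman and A. Thorup, *Conormal geometry of maximal minors*, arXiv:alg-geom/9708018.

[N] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS **111** (2010), 1–169.

[Ra] C. P. Ramanujam, *On a certain purity theorem*, J. Indian Math. Soc. **34** (1970), 1–9.

[Ri] J. Riou, *Classes de Chern, morphismes de Gysin, pureté absolue*, Exposé XVI in *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque **363–364** (2014).

[S] R. R. Simha, *Über die kritischen Werte gewisser holomorpher Abbildungen*, Manuscripta Math. **3** (1970), 97–104.

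[SGA4] M. Artin, A. Grothendieck and J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*, Tome 3, Lecture Notes in Math. **305**, Springer, 1973.
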